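\documentclass[12pt]{article}

\usepackage{amsmath,amsthm,amssymb,fullpage}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand\Z{{\mathbb Z}}
\newcommand\Q{{\mathbb Q}}
\newcommand\R{{\mathbb R}}
\newcommand\PP{{\mathbb P}}
\newcommand\E{{\mathbb E}}
\newcommand\W{{\mathrm W}}
\newcommand\M{{\mathrm M}}
\newcommand\Lip{{\mathrm {Lip}}}
\newcommand\y{{\mathbf y}}
\newcommand\eps{\varepsilon}

\begin{document}

\begin{center}
\textbf{\LARGE Optimal matching in dimension three} \\
\vskip 2mm
\textbf{\LARGE is universal}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}
\vskip 7mm

\begin{abstract}
\noindent
We show that every finite metric space is realized, with distortion
arbitrarily close to~$1$, by the optimal matching distances between finite
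subsets of $\R^3$. Moreover, the Kantorovich norm on $\R^d$, $d \geq 3$, has
no finite cotype. This settles in these dimensions a question going back to
J.~Bourgain. The proof exploits the square root cancellation between scales
which underlies the Ajtai-Koml\'os-Tusn\'ady theorem. As a consequence, the
spaces of Lipschitz functions on $\R^d$, $d \geq 3$, are mutually isomorphic
and fail the approximation property. The planar case remains open.
\end{abstract}


\section{Introduction} \label{sec.1}

For two sets $P = \{x_1, \ldots, x_N\}$ and $Q = \{y_1, \ldots, y_N\}$ of
points of $\R^d$, the optimal matching cost is
$$
\M(P,Q) \, = \, \min_\sigma \, \sum_{k=1}^N |x_k - y_{\sigma(k)}| ,
$$
where $\sigma$ ranges over the permutations and $|\cdot|$ denotes Euclidean
length. By the theorem of Ajtai, Koml\'os and Tusn\'ady (AKT) \cite{AKT84},
its expectation is of order $\sqrt{N \log N}$ for independent uniform points
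in the unit square. Each of the $\log N$ relevant dyadic scales would cost
$\sqrt N$ on its own, but the displacements required by different scales are
nearly orthogonal and partly cancel. S.~Bobkov and M.~Ledoux \cite{BL21} made
this transparent by dominating the cost, after smoothing, by a Hilbertian norm
on Fourier coefficients. Their bound has the correct order for uniform samples
in every dimension. The related linearization of \cite{AST19} gives the exact
planar constant for the quadratic cost, and for $\M$ itself the constant on
the torus has recently been identified in \cite{AGGT26}.

One may ask whether this Hilbertian behaviour is a feature of uniform samples
or a property of the matching distance itself. Here is a very weak form of
the question. Take $n$ pairs $(P_k,Q_k)$ of finite sets, all disjoint, with
$|P_k| = |Q_k|$ and $\M(P_k,Q_k) \geq 1$. For each $k$, toss a coin to decide
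which of $P_k$ and $Q_k$ is red and which is blue, and then match all the red
points with all the blue ones. Must the expected cost tend to infinity with
$n$? On the line it is at least of order $\sqrt n$. In the language of
probability in Banach spaces \cite{LT91}, the question is whether the
Kantorovich norm on $\R^d$ has finite cotype. This is equivalent to asking
whether the Kantorovich metric $\W_1$ fails to be \emph{universal}, that is,
fails to contain all finite metric spaces with uniformly bounded distortion
(cf.~\cite{ANN18}).

The problem was raised in the plane by J.~Bourgain \cite{B86}, who proved
that $\W_1$ over $\ell_1$ is universal. It is known that the planar
Kantorovich norm does not embed into $\mathrm{L}^1$ \cite{K75,NS07}. The
closest earlier result is due to A.~Andoni, A.~Naor and O.~Neiman
\cite{ANN18}. They showed that for $p>1$ and every finite metric $\rho$, the
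metric $\rho^{1/p}$ embeds almost isometrically into $\W_p$ over $\R^3$. Their
argument needs $p>1$, and they record the case $p=1$ as open in every finite
dimension $d \geq 2$. To our knowledge it has remained so.

We solve the problem here for all $d \geq 3$. Given any metric $\rho$ on
$\{1, \ldots, n\}$ and any $\eps >0$, we construct sets
$P_1, \ldots, P_n \subset [0,1]^3$ of equal cardinality such that, for some
$c>0$,
\begin{equation} \label{eq.universal}
c \, \rho(i,j) \, \leq \, \M(P_i,P_j) \, \leq \, (1+\eps) \, c \, \rho(i,j),
\qquad 1 \leq i,j \leq n .
\end{equation}
The coin tossing question has a negative answer in a strong sense: the total
cost may be at most $1+\eps$ whatever the coins show. In fact, every
finite-dimensional normed space is almost isometric to a
$(1+\eps)$-complemented subspace of the Kantorovich space over $\R^3$. It
follows that the spaces $\Lip_0(\R^d)$ of Lipschitz functions, $d \geq 3$, fail
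the approximation property and are all isomorphic. Their dependence on $d$ was
another open problem (cf.~\cite{CCD19}). Our construction uses wires that must
not cross, and it does not decide Bourgain's original case $d=2$.

The starting point is borrowed from \cite{ANN18}. Each pair $i,j$ is joined by
a wire in $\R^3$, interrupted by a gap which encodes $\rho(i,j)$. When $p>1$,
transport along a wire is almost free because it can be split into many small
moves. When $p=1$ nothing is gained in this way, and we appeal instead to the
AKT cancellation. We superpose copies of the wiring at $K$ scales so that they
share their wires in one direction. The cost of these wires then grows like
$\sqrt K$, while that of the gaps grows like $K$. The dual Lipschitz function
is a sum over scales, stopped when its slope becomes too large, as in the
classical proof of the AKT lower bound \cite{AKT84,T14}. A combinatorial
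property, preserved by the superposition, allows us to repeat the operation in
each of the three coordinate directions.

Section~\ref{sec.2} fixes the notation and describes the objects on which the
construction acts, and Section~\ref{sec.3} gives the initial wiring. The
superposition of scales is carried out in Section~\ref{sec.4} and is combined
with a change of coordinates in Section~\ref{sec.5}. The main theorem follows
in Section~\ref{sec.6}. The last two sections draw the consequences for random
signs and for spaces of Lipschitz functions.


\section{Kantorovich metric} \label{sec.2}

The measures to be transported all have finite support. The Kantorovich
distance $\W_1(\mu,\nu)$ between two probability measures on a metric space
$X$ is the least mean distance achieved by a coupling. By the
Kantorovich-Rubinstein theorem (cf.~\cite{V03}), it equals $\|\mu - \nu\|_\W$
where, for a signed measure $\eta$ of total mass zero,
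$$
\|\eta\|_\W \, = \, \sup \Big\{ \int u \, d\eta \, ; \;
   u : X \to \R \text{ is $1$-Lipschitz} \Big\} .
$$
This is also the least cost of transporting $\eta^+$ onto $\eta^-$. In
particular $\M(P,Q) = \|\sum_k (\delta_{x_k} - \delta_{y_k})\|_\W$. If $F$ is
a $1$-Lipschitz map from $X$ into a normed space, composition with linear
functionals shows that
\begin{equation} \label{eq.dual}
\Big\| \int F \, d\eta \Big\| \, \leq \, \|\eta\|_\W .
\end{equation}

We shall only move mass parallel to the axes of $\R^3$. For $\ell = 1,2,3$, an
\emph{$\ell$-line} is a line parallel to the $\ell$-th axis, and $\eta$ is
\emph{$\ell$-balanced} if it gives mass zero to every $\ell$-line. Write the
points of $\R^3$ as $(t,y)$, where $t$ is the $\ell$-th coordinate and
$y \in \R^2$ collects the other two. The \emph{flux} and the \emph{cost} of an
$\ell$-balanced measure $\eta$ are
$$
J(t,y) \, = \, \eta \big( (-\infty,t] \times \{y\} \big), \qquad
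\|\eta\|_{(\ell)} \, = \, \sum_y \int_\R |J(t,y)| \, dt .
$$
Integration by parts on each line gives $\|\eta\|_\W \leq \|\eta\|_{(\ell)}$.
The cost is a norm on $\ell$-balanced measures, and it is multiplied by
$\lambda$ under push-forward by a map $x \mapsto x_0 + \lambda x$, $\lambda>0$.

Until Section~\ref{sec.6}, we fix distinct points $u_1, \ldots, u_n$,
$n \geq 2$, of a finite-dimensional normed space $(Y, \|\cdot\|)$, and set
$\rho_{ij} = \|u_i - u_j\|$. We also fix a Euclidean norm
$\|\cdot\|_2 \geq \|\cdot\|$ on $Y$.

A \emph{grid} is a product $\Gamma = I_1 \times I_2 \times I_3$ of finite
subsets of $\R$, each with at least two points. The \emph{gaps} of $I_\ell$
are the open intervals between consecutive points. On a given $\ell$-line, the
flux of a measure supported by $\Gamma$ is constant in each gap. A
\emph{network} consists of a grid $\Gamma$, a map $F : \Gamma \to Y$, and
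signed measures $\mu_i$ and $\eta^0_{ij}, \ldots, \eta^3_{ij}$ on $\Gamma$ such
that, for all $1 \leq i<j \leq n$,
\begin{equation} \label{eq.network}
\mu_j - \mu_i \, = \, \eta^0_{ij} + \eta^1_{ij} + \eta^2_{ij} + \eta^3_{ij} ,
\qquad \int F \, d(\mu_j - \mu_i) \, = \, u_j - u_i .
\end{equation}
Here $\eta^\ell_{ij}$ is required to be $\ell$-balanced for $\ell = 1,2,3$, and
$\eta^0_{ij}$ to be $1$-balanced with $\|\eta^0_{ij}\|_{(1)} \leq \rho_{ij}$.
For $\ell = 1,2,3$, we denote by $L_\ell$ the Lipschitz constant of $F$ along
the $\ell$-lines of the grid, and put
$$
C_\ell \, = \, \max_{i<j} \, \|\eta^\ell_{ij}\|_{(\ell)} .
$$
One should think of $\eta^0_{ij}$ as the useful part of the transport, and of
$C_\ell$ as the cost of the wires in direction $\ell$. The goal is a network
for which $L_1$ is at most slightly larger than $1$, and
$L_2, L_3, C_1, C_2, C_3$ are small.

Say that an $\ell$-line \emph{carries flux} across a gap $e$ of $I_\ell$ if
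one of the measures $\eta^\ell_{ij}$ has non-zero flux there. The network is
\emph{graded} in direction $\ell$ if there is a map $h$ from the gaps of
$I_\ell$ into a totally ordered set with the following property.
\begin{quote}
If an $\ell$-line of the grid carries flux across the gap $e$, and if on the
same line $F$ takes different values at the two ends of the gap $e'$, then
$h(e) < h(e')$.
\end{quote}
This property does not involve the lengths of the gaps.

To \emph{pad} a network in direction $\ell$ means to add one point at each end
of $I_\ell$ and to set $F=0$ on the two new faces of the grid, keeping the
same measures. Padding preserves $C_1, C_2, C_3$ and the constants $L_r$,
$r \neq \ell$. It also preserves gradings. Indeed, the new $r$-lines carry no
flux, and in direction $\ell$ we give the two new gaps a grade larger than all
the others.


\section{Wiring} \label{sec.3}

Let $\eps>0$ and take $I_2 = I_3 = \{1, \ldots, n\}$. The set $I_1 \subset \Q$
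contains two consecutive points $t_{ij} < t'_{ij}$ for each pair $i<j$, with
$$
\frac{\rho_{ij}}{1+\eps} \, \leq \, t'_{ij} - t_{ij} \, \leq \, \rho_{ij} ,
$$
and no other points. The intervals $[t_{ij}, t'_{ij}]$ are placed at mutual
distances at least $\max \rho_{ij}$. On the plane $x_1 = t_{ij}$, define
$$
F(t_{ij}, a, b) \, = \,
\begin{cases} u_i & \text{if } b = i, \\ u_a & \text{if } b \neq i. \end{cases}
$$
On the plane $x_1 = t'_{ij}$ use the same values, with the single exception
$F(t'_{ij}, j, i) = u_j$. Across the gap $(t_{ij}, t'_{ij})$, the map $F$ thus
changes on only one $1$-line, by $u_j - u_i$. Across the other gaps its slope
is at most $1$. Hence $L_1 \leq 1+\eps$. Note that $F(t,a,a) = u_a$ for all
$t \in I_1$ and all $a$.

Let $\mu_i$ be the Dirac mass at $(t_{12}, i, i)$, so that
$\int F \, d\mu_i = u_i$. For $i<j$, consider the path
$$
(t_{12},i,i) \, \to \, (t_{ij},i,i) \, \to \, (t_{ij},j,i) \, \to \,
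(t'_{ij},j,i) \, \to \, (t'_{ij},j,j) \, \to \, (t_{12},j,j) ,
$$
and associate with a step $x \to x'$ the measure $\delta_{x'} - \delta_x$. Let
$\eta^1_{ij}$ be the sum of the first and last steps, and let $\eta^2_{ij}$,
$\eta^0_{ij}$, $\eta^3_{ij}$ be the second, third and fourth steps
respectively. This defines a network. The map $F$ is identically $u_i$ on the
grid lines containing the first two steps, and identically $u_j$ on those
containing the last two. Since $F$ is constant on every line which carries
flux, any map $h$ is a grading. We record the outcome.

\begin{lemma} \label{lem.wiring}
For every $\eps>0$, there is a network with $I_1 \subset \Q$ and
$L_1 \leq 1+\eps$ which is graded in directions $2$ and $3$, and such that $F$
is constant on every $1$-line which carries flux.
\end{lemma}


\section{Superposition} \label{sec.4}

We now show how to reduce the cost of the wires in one direction without harm
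in the other two. Fix $\ell \in \{1,2,3\}$ and a network which has been padded
in direction $\ell$, with $I_\ell \subset \Q$. Write the points of the grid as
$(t,y) \in I_\ell \times \Sigma$, where $\Sigma \subset \R^2$ is the product of
the other two factors, and let $T$ be the diameter of $I_\ell$. Extend
$F(\cdot, y)$ affinely to each gap, which does not change $L_1, L_2, L_3$, and
denote by $J_{ij}$ the flux of $\eta^\ell_{ij}$.

Let $w$ be a probability measure on $\Sigma$ such that $w(y)>0$ whenever the
line $y$ carries flux. Let $A, B, s > 0$ satisfy, with the convention $0/0=0$,
\begin{equation} \label{eq.AB}
\max_{i<j} \sum_{y \in \Sigma} \frac{1}{w(y)} \int J_{ij}(t,y)^2 \, dt
   \, \leq \, A , \qquad
\sum_{y \in \Sigma} w(y) \int \|\partial_t F(t,y)\|_2^2 \, dt
   \, \leq \, B \, \leq \, \frac{s^2 T}{2} \, ,
\end{equation}
the integrals being over the convex hull of $I_\ell$. We construct a new
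network in which the wires in direction $\ell$ cost at most $4\sqrt{AB}/s$.

\medskip

We begin with a normalization. Translate the network so that $I_\ell$ has
endpoints $0$ and $T$, and let $\tau$ be the translation by $T$ in direction
$\ell$. Replace $\Gamma$ by $\Gamma \cup \tau \Gamma$ and set
$F \circ \tau = -F$, which is consistent since $F$ vanishes on the common face.
Replace every measure $\eta$ of the network by $\frac12 (\eta - \tau_* \eta)$.
Then dilate $\R^3$ by $\lambda = 1/(2T)$, multiplying the values of $F$ by
$\lambda$ and the measures by $1/\lambda$. The result is a network with the
same constants $L_r$, no larger constants $C_r$, and the same gradings in the
directions $r \neq \ell$. It satisfies \eqref{eq.AB} with $(AT, B/T, 1)$ in
place of $(A,B,T)$, so that the product $AB$ is unchanged. We may therefore
assume that $I_\ell$ has endpoints $0$ and $1$, that $B \leq s^2/2$, and that
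\begin{equation} \label{eq.centered}
\int_0^1 J_{ij}(t,y) \, dt \, = \, 0 \quad (y \in \Sigma), \qquad
\int t \, d(\mu_j - \mu_i)(t,y) \, = \, 0 .
\end{equation}
The last identity holds because $\mu_j - \mu_i$ had total mass zero before the
doubling. The map $F$ and all the measures still vanish on the faces $t=0$ and
$t=1$. We extend $F$ and $J_{ij}$ to $1$-periodic functions of $t$, and
$\partial_t$ stands for the right derivative.

Set $K = \lfloor s^2/(2B) \rfloor$, so that
\begin{equation} \label{eq.K}
\frac{s^2}{4B} \, \leq \, K \, \leq \, \frac{s^2}{2B} \, ,
\end{equation}
and let $m$ be a large integer such that $m I_\ell \subset \Z$. We identify a
word $\y = (y_0, \ldots, y_{K-1}) \in \Sigma^K$ with the point
$\sum_k m^{-k} y_k$ of $\R^2$. For $m$ large enough and each $r \neq \ell$, the
corresponding map from $I_r^K$ into $\R$ is strictly increasing for the
lexicographic order. The new grid is
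$$
\Gamma' \, = \, \big( m^{-K} \Z \cap [0,1] \big) \times \Sigma^K .
$$

Equip $[0,1) \times \Sigma^K$ with the probability measure
$\PP = dt \otimes w^{\otimes K}$, and put
$$
f_k(t,\y) \, = \, (\partial_t F)(m^k t, y_k), \qquad 0 \leq k < K .
$$
The vector $f_k$ depends only on $y_k$ and on the $(k+1)$-th digit of $t$ in
base $m$. The $f_k$ are therefore independent. They are centered since
$F(0,y) = F(1,y)$, and $\E \|f_k\|_2^2 \leq B$. For every $(t,\y)$, let
$\chi_k(t,\y)$ be equal to $1$ if
$$
\| f_0 + \cdots + f_{k'} \|_2 \, \leq \, s \quad \text{for all } k' < k,
$$
and to $0$ otherwise. Thus $\chi_0 = 1$, and $\chi_k$ depends only on
$y_0, \ldots, y_{k-1}$ and $\lfloor m^k t \rfloor$. By Kolmogorov's maximal
inequality and \eqref{eq.K}, $\PP(\chi_k = 0) \leq KB/s^2 \leq \frac12$. Hence
\begin{equation} \label{eq.Z}
Z \, = \, \sum_{k=0}^{K-1} \E (\chi_k) \, \geq \, \frac K2 \, .
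\end{equation}

The new map is
\begin{equation} \label{eq.newF}
F'(t,\y) \, = \, \sum_{k=0}^{K-1} m^{-k} \chi_k(t,\y) \, F(m^k t, y_k) ,
\end{equation}
with $F'(1,\y) = 0$. Its $k$-th term vanishes for $t \in m^{-k}\Z$, and these
are the only points where $\chi_k$ may jump. Each term is thus continuous and
piecewise affine in $t$, and $\partial_t F' = \sum_k \chi_k f_k$. If $k$ is the
last index with $\chi_k=1$, this derivative is $(f_0 + \cdots + f_{k-1}) + f_k$.
Consequently, on every $\ell$-line of $\Gamma'$,
\begin{equation} \label{eq.slope}
\|\partial_t F'\| \, \leq \, s + L_\ell .
\end{equation}

The new measures are averages of small copies of the old ones. Given $(t,\y)$
and $k$, define $\phi_k : \Gamma \to \Gamma'$ by
$$
\phi_k(t',y') \, = \, \Big( m^{-k} \big( \lfloor m^k t \rfloor + t' \big), \,
   (y_0, \ldots, y_{k-1}, y', y_{k+1}, \ldots, y_{K-1}) \Big) .
$$
As a map on $\R^3$, it is of the form $x \mapsto x_0 + m^{-k} x$. We apply to
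every measure of the network the linear operator
\begin{equation} \label{eq.S}
S \eta \, = \, \frac 1Z \sum_{k=0}^{K-1} m^k \,
   \E \big( \chi_k \, (\phi_k)_* \eta \big) .
\end{equation}
The first identity of \eqref{eq.network} is preserved by linearity. If $\eta$
is $r$-balanced for some $r \in \{1,2,3\}$, so is $S\eta$, and the triangle
inequality together with the definition of $Z$ yields
\begin{equation} \label{eq.contraction}
\|S \eta\|_{(r)} \, \leq \, \|\eta\|_{(r)} .
\end{equation}
In particular $\|S\eta^0_{ij}\|_{(1)} \leq \rho_{ij}$.

To check the second identity of \eqref{eq.network}, fix $(t,\y)$ and $k$ with
$\chi_k(t,\y) = 1$, and evaluate \eqref{eq.newF} at $\phi_k(t',y')$ for
$(t',y') \in \Gamma$. The terms of index less than $k$ are affine in $t'$ and
do not depend on $y'$. The terms of index greater than $k$ vanish because
$mt' \in \Z$. Hence there are $v_0, v_1 \in Y$ such that
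$$
F' \big( \phi_k(t',y') \big) \, = \, v_0 + t' v_1 + m^{-k} F(t',y'),
\qquad (t',y') \in \Gamma .
$$
The measure $\mu_j - \mu_i$ has mass zero and satisfies \eqref{eq.centered},
so it annihilates $v_0 + t' v_1$. Therefore
$$
\int F' \, d(S\mu_j - S\mu_i) \, = \,
\frac 1Z \sum_{k=0}^{K-1} \E(\chi_k) \, (u_j - u_i) \, = \, u_j - u_i ,
$$
and we have obtained a network.

We come to the cancellation. Fix $i<j$ and let
$g_k(t,\y) = J_{ij}(m^k t, y_k)/w(y_k)$. In \eqref{eq.S}, prescribed values of
$\lfloor m^k t \rfloor$ and of the letters $y_{k'}$, $k' \neq k$, have
probability $m^{-k} \prod_{k' \neq k} w(y_{k'})$. The flux of $S \eta^\ell_{ij}$
at $(t,\y)$ is thus
$$
\frac 1Z \sum_{k=0}^{K-1} \chi_k \, J_{ij}(m^k t, y_k) \prod_{k' \neq k} w(y_{k'})
\, = \, \frac{w^{\otimes K}(\y)}{Z} \, \sum_{k=0}^{K-1} \chi_k \, g_k .
$$
Like $f_k$, the variable $g_k$ depends only on $y_k$ and on the $(k+1)$-th
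digit of $t$. It is centered by \eqref{eq.centered}, and $\E (g_k^2) \leq A$ by
\eqref{eq.AB}. The products $\chi_k g_k$ are therefore martingale differences.
By \eqref{eq.Z} and \eqref{eq.K},
\begin{equation} \label{eq.cancel}
\|S \eta^\ell_{ij}\|_{(\ell)} \, = \,
\frac 1Z \, \E \, \bigg| \sum_{k=0}^{K-1} \chi_k \, g_k \bigg|
\, \leq \, \frac 2K \, \sqrt{KA} \, \leq \, \frac{4 \sqrt{AB}}{s} \, .
\end{equation}

It remains to examine a direction $r \neq \ell$. Let $(t,\y)$ and $(t,\y')$ be
distinct points of an $r$-line of $\Gamma'$, and let $k$ be the first index
with $y_k \neq y'_k$. The terms of \eqref{eq.newF} of index less than $k$ agree
at the two points, and so does $\chi_k$. Hence, with a constant $c$
independent of $m$,
$$
\|F'(t,\y) - F'(t,\y')\| \, \leq \, m^{-k} \Big( L_r \, |y_k - y'_k| + \frac cm \Big),
$$
whereas the two points are at distance at least $m^{-k}(|y_k - y'_k| - c/m)$.
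For $m$ large enough, the Lipschitz constant of $F'$ along $r$-lines is thus
at most $L_r + s$.

Suppose finally that $h$ is a grading in direction $r$. A gap of the new grid
in this direction separates two consecutive words of $I_r^K$. If they first
differ at index $k$, their letters of index $k$ are the ends of a gap $e$ of
$I_r$. We say that the new gap has type $(k,e)$, and give it the grade
$(-k, h(e))$, with the lexicographic order.

Consider an $r$-line $D'$ of $\Gamma'$ which carries flux. It is determined by
its $\ell$-th coordinate $t$ and by the word $(z_0, \ldots, z_{K-1})$ of its
remaining coordinate. Since the measures do not charge the faces $t'=0$ and
$t'=1$, the $k$-th term of \eqref{eq.S} is supported on points with
$t \in m^{-k-1}\Z \setminus m^{-k}\Z$. Hence a single index $k$ contributes to
the measures $S\eta^r_{ij}$ on $D'$. Let $D$ be the $r$-line of $\Gamma$
determined by $m^k t - \lfloor m^k t \rfloor$ and $z_k$. The restriction of
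$S\eta^r_{ij}$ to $D'$ is a combination of copies of the restriction of
$\eta^r_{ij}$ to $D$. Each copy has mass zero and is supported on words which
differ only at index $k$. It follows that
\begin{itemize}
\item[(a)] $D'$ carries no flux across gaps of type $(k',e)$ with $k'<k$, and
it carries flux across a gap of type $(k,e)$ only if $D$ does so across $e$.
\end{itemize}
On the other hand, the terms of \eqref{eq.newF} of index greater than $k$
vanish on $D'$. The terms of index less than $k$, as well as $\chi_k$, depend
only on the letters of index less than $k$. Therefore
\begin{itemize}
\item[(b)] on $D'$, the map $F'$ does not change across gaps of type $(k',e')$
with $k'>k$, and it changes across a gap of type $(k,e')$ only if $F$ changes
across $e'$ on $D$.
\end{itemize}
By (a), the first component of the grade of a gap with flux is at most $-k$.
By (b), the first component of the grade of a gap across which $F'$ changes is
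at least $-k$. If both are equal to $-k$, the second components satisfy
$h(e) < h(e')$. The new network is thus graded in direction $r$.

Together with \eqref{eq.slope}, \eqref{eq.contraction} and \eqref{eq.cancel},
this proves the following statement, in which primes refer to the new network.

\begin{proposition} \label{prop.main}
Consider a network padded in direction $\ell$, with $I_\ell \subset \Q$, and
let $w, A, B, s$ satisfy \eqref{eq.AB}. There is a network such that
$$
C'_\ell \, \leq \, \frac{4 \sqrt{AB}}{s} \, , \qquad
C'_r \, \leq \, C_r \quad (r \neq \ell), \qquad
L'_r \, \leq \, L_r + s \quad (r = 1,2,3).
$$
It is graded in each direction $r \neq \ell$ in which the given network is
graded.
\end{proposition}


\section{Stretching} \label{sec.5}

The role of a grading is to make the product $AB$ small. Let $\ell \in \{2,3\}$
and consider a network graded in direction $\ell$. We may assign arbitrary
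positive lengths to the gaps of $I_\ell$, carrying $F$ and the measures along
with the points of the grid. This affects $C_\ell$ and $L_\ell$, but not the
constants of the other directions, the gradings, or the conditions in the
definition of a network.

Pad the network in direction $\ell$ and number the grades by positive
integers. For a large integer $\Lambda$, give each gap $e$ of $I_\ell$ the
length $\Lambda^{h(e)}$, with $I_\ell \subset \Z$. Below, $c$ denotes a constant
independent of $\Lambda$. Since all the gaps have length at least $\Lambda$, we
have $L_\ell \leq c/\Lambda$.

For $y \in \Sigma$, let $H(y)$ be the largest grade of a gap across which the
line $y$ carries flux, with $H(y) = 0$ if there is none. On this line, $F$
changes only across gaps of grade at least $H(y)+1$. The values of the fluxes
and the increments of $F$ do not depend on $\Lambda$, so that
$$
\int J_{ij}(t,y)^2 \, dt \, \leq \, c \, \Lambda^{H(y)}, \qquad
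\int \|\partial_t F(t,y)\|_2^2 \, dt \, \leq \, c \, \Lambda^{-H(y)-1} .
$$
Choose $w(y) = \Lambda^{H(y)}/\Theta$, where
$\Theta = \sum_y \Lambda^{H(y)} \geq 1$. The two sums in \eqref{eq.AB} are then
bounded by
$$
A \, = \, c \, |\Sigma| \, \Theta , \qquad
B \, = \, \frac{c \, |\Sigma|}{\Theta \Lambda} \, .
$$
Both $B$ and $AB$ tend to $0$ as $\Lambda \to \infty$, while $T \geq 1$. An
application of Proposition~\ref{prop.main} with $s = \eps$ and $\Lambda$ large
gives the next lemma.

\begin{lemma} \label{lem.stretching}
Let $\eps>0$ and let a network be graded in a direction $\ell \in \{2,3\}$.
There is a network such that $C'_\ell \leq \eps$, $L'_\ell \leq 2\eps$, and
$C'_r \leq C_r$, $L'_r \leq L_r + \eps$ for $r \neq \ell$. It is graded in each
direction $r \neq \ell$ in which the given network is graded.
\end{lemma}


\section{Application to universality} \label{sec.6}

We treat the three directions in turn. Let $\eps>0$, take the network of
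Lemma~\ref{lem.wiring}, and pad it in direction $1$ with two gaps of large
integer length $\Lambda$. The bound $L_1 \leq 1+\eps$ remains valid. Let $w$ be
uniform on the $1$-lines which carry flux. On these lines $F$ changes only
across the two new gaps. Hence \eqref{eq.AB} holds with $s = \eps$, with $A$
independent of $\Lambda$, and with $B = O(1/\Lambda)$. For $\Lambda$ large,
Proposition~\ref{prop.main} produces a network, graded in directions $2$ and
$3$, with $C_1 \leq \eps$ and $L_1 \leq 1+2\eps$. We then apply
Lemma~\ref{lem.stretching} in direction $2$, and once more in direction $3$.
The final network satisfies
$$
C_1, C_2, C_3 \, \leq \, \eps, \qquad L_1 \, \leq \, 1 + 4\eps, \qquad
L_2 \, \leq \, 3\eps, \qquad L_3 \, \leq \, 2\eps .
$$

By \eqref{eq.network}, $\|\mu_j - \mu_i\|_\W \leq \rho_{ij} + 3\eps$. Extend
$F$ to the convex hull of the grid by affine interpolation in each variable,
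and then to $\R^3$ by composition with the nearest point projection. The
extension is Lipschitz with constant $L_1+L_2+L_3 \leq 1+9\eps$.

The signed measures $\mu_i$ have equal total masses. After adding
$\sum_k |\mu_k|$ to each of them, they are positive with a common mass
$\kappa>0$, and their differences are unchanged. Divide them by $\kappa$,
multiply $F$ by $\kappa$, and transport the measures and the map by the
dilation of ratio $(1+9\eps)\kappa$. We obtain probability measures $\mu_i$ and
a $1$-Lipschitz map $F$ such that
$$
\int F \, d(\mu_j - \mu_i) \, = \, u_j - u_i , \qquad
\W_1(\mu_i,\mu_j) \, \leq \, (1+9\eps)(\rho_{ij} + 3\eps) .
$$
Adding a constant to $F$ ensures that $\int F \, d\mu_i = u_i$ for all $i$.
Since $\eps$ is arbitrary and the $\rho_{ij}$ are positive, the lower bound
\eqref{eq.dual} completes the proof of our main result.

\begin{theorem} \label{thm.main}
Let $u_1, \ldots, u_n$ be points of a finite-dimensional normed space $Y$, and
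let $\eps>0$. There exist finitely supported probability measures
$\mu_1, \ldots, \mu_n$ on $\R^3$ and a $1$-Lipschitz map $F : \R^3 \to Y$ such
that $\int F \, d\mu_i = u_i$ for every $i$, and
$$
\|u_i - u_j\| \, \leq \, \W_1(\mu_i,\mu_j) \, \leq \, (1+\eps) \, \|u_i - u_j\| ,
\qquad 1 \leq i,j \leq n .
$$
\end{theorem}

Any metric space with $n$ points is isometric to a subset of $\ell_\infty^n$,
through $i \mapsto \rho(i,\cdot)$. Every finite metric space therefore embeds
with distortion $1+\eps$ into $\W_1$ over $\R^3$, and hence over $\R^d$ for all
$d \geq 3$. To obtain \eqref{eq.universal}, apply the theorem with $\eps/2$,
approximate each $\mu_i$ in $\W_1$ by the uniform measure on $N$ distinct
points, and rescale into the unit cube.


\section{Random signs} \label{sec.7}

Theorem~\ref{thm.main} has a linear version, which we derive by a discrete
form of the lifting of G.~Godefroy and N.~Kalton \cite{GK03}. Let $Y$ be $\R^D$
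with an arbitrary norm. Choose a finite set $G \subset \Z^D \setminus \{0\}$
such that the convex hull of the vectors $a/\|a\|$, $a \in G$, contains the
ball of radius $1/(1+\eps)$. For a measure $\eta$ on $Y$, put
$\Delta_a \eta = \eta * \delta_a - \eta$, so that
$\|\Delta_a \eta\|_\W \leq \|a\| \, |\eta|(Y)$. Let $\gamma$ be the uniform
probability measure on $\{1, \ldots, R\}^D$. For fixed $a, b \in \Z^D$, the total
variation of $\Delta_b \gamma$ is $O(1/R)$, and thus
$$
\| \Delta_{a+b} \gamma - \Delta_a \gamma - \Delta_b \gamma \|_\W
\, = \, \| \Delta_a \Delta_b \gamma \|_\W \, = \, O(1/R) .
$$
If $e_1, \ldots, e_D$ is the canonical basis, the linear map
$Vv = \sum_k v_k \, \Delta_{e_k} \gamma$ therefore satisfies
$\|Va - \Delta_a \gamma\|_\W = O(1/R)$ for $a \in G$. For $R$ large, it follows
that $\|Va\|_\W \leq (1+\eps)\|a\|$ on $G$, and hence
$\|Vv\|_\W \leq (1+\eps)^2 \|v\|$ on $Y$. Moreover $\int x \, d(Vv)(x) = v$.

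Apply Theorem~\ref{thm.main} to the points $u_i$ of $\{1, \ldots, R+1\}^D$, and
set $Uv = \sum_i (Vv)(\{u_i\}) \, \mu_i$. Then $\int F \, d(Uv) = v$.
Decomposing $Vv$ along an optimal transport plan shows that
$\|Uv\|_\W \leq (1+\eps) \|Vv\|_\W$. After a change of $\eps$, we arrive at the
following conclusion.

\begin{corollary} \label{cor.linear}
For every finite-dimensional normed space $Y$ and every $\eps>0$, there exist a
linear map $U$ from $Y$ into the finitely supported measures of mass zero on
$\R^3$, and a $1$-Lipschitz map $F : \R^3 \to Y$, such that
$$
\int F \, d(Uv) \, = \, v \quad \text{and} \quad
\|v\| \, \leq \, \|Uv\|_\W \, \leq \, (1+\eps) \|v\| , \qquad v \in Y .
$$
In particular, for every $n$ there are measures $\eta_1, \ldots, \eta_n$ with
$\|\eta_k\|_\W \geq 1$ and
\begin{equation} \label{eq.signs}
\bigg\| \sum_{k=1}^n \xi_k \, \eta_k \bigg\|_\W \, \leq \, 1+\eps
\quad \text{for all } \xi_1, \ldots, \xi_n \in \{-1,1\},
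\end{equation}
so that the Kantorovich norm on $\R^d$, $d \geq 3$, has no finite cotype.
\end{corollary}

The second assertion is the case $Y = \ell_\infty^n$, $\eta_k = U e_k$. One may
approximate the weights of the $\eta_k$ by rationals, clear denominators, split
the atoms into distinct nearby points, and rescale. This gives the pairs
$(P_k,Q_k)$ announced in the introduction.

The corollary also marks a limit of the linear methods of \cite{AST19,BL21}.
These bound $\|\eta\|_\W$, in effect, by the total variation of a vector field
with divergence $\eta$ which depends linearly on $\eta$. Since $\mathrm{L}^1$
has cotype $2$, any such bound, applied to \eqref{eq.signs} with independent
symmetric signs, has expectation at least of order $\sqrt n$. In dimension
$d \geq 3$, no choice of weight or of smoothing kernel can thus make the method
sharp up to a constant for all sums of independent random measures.


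\section{Spaces of Lipschitz functions} \label{sec.8}

For a real Banach space $X$, let $\Lip_0(X)$ be the space of real Lipschitz
functions on $X$ vanishing at the origin, normed by the Lipschitz constant. It
is the dual of the completion $\mathcal{F}(X)$ of the finitely supported
measures of mass zero under $\|\cdot\|_\W$, and $\mathcal{F}(X)$ is separable
when $X$ is (cf.~\cite{GK03}).

\begin{corollary} \label{cor.lip}
The dual of every separable Banach space is isomorphic to a complemented
subspace of $\Lip_0(\R^3)$. For every separable Banach space $X$ of dimension at
least $3$, finite or infinite, $\Lip_0(X)$ is isomorphic to $\Lip_0(\R^3)$ and
fails the approximation property.
\end{corollary}

\begin{proof}
By a theorem of P.~Kaufmann \cite{K15}, $\mathcal{F}(X)$ is isomorphic to
$\ell_1(\mathcal{F}(X))$ for every Banach space $X$. Hence $\Lip_0(X)$ is
isomorphic to $\ell_\infty(\Lip_0(X))$, and in particular to its square.

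For the first claim we follow an argument of W.~B.~Johnson \cite{J72}. Let $E$
be separable, and let $Y_1 \subset Y_2 \subset \cdots$ be finite-dimensional
subspaces with dense union. Restriction embeds $E^*$ into the $\ell_\infty$-sum
of the $Y_k^*$. This embedding has a left inverse of norm one, given by the
pointwise limit on $\bigcup_k Y_k$ along a free ultrafilter. Next, let $U$ and
$F$ be given by Corollary~\ref{cor.linear} for $Y_k$ and $\eps=1$, with
$F(0)=0$. The map $v^* \mapsto v^* \circ F$ from $Y_k^*$ into $\Lip_0(\R^3)$ has
norm at most~$1$. It has a left inverse of norm at most $2$, which sends $u$ to
the functional $v \mapsto \int u \, d(Uv)$. Thus $E^*$ is isomorphic to a
complemented subspace of $\ell_\infty(\Lip_0(\R^3))$, and therefore of
$\Lip_0(\R^3)$.

P.~Enflo \cite{E73} constructed a separable reflexive space without the
approximation property. This space is the dual of a separable space, and the
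property passes to complemented subspaces. It follows that $\Lip_0(\R^3)$ fails
it.

Finally, the first claim with $E = \mathcal{F}(X)$ shows that $\Lip_0(X)$ is
isomorphic to a complemented subspace of $\Lip_0(\R^3)$. The converse follows by
composing functions with a bounded projection of $X$ onto a three-dimensional
subspace. Both spaces are isomorphic to their squares, so they are isomorphic
by Pe{\l}czy\'nski's decomposition method.
\end{proof}

\vskip 5mm

\end{document}
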